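# Quantum geometric Langlands duality in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an almost simple group and $X$ a smooth projective curve of genus at least two, over an algebraically closed field of characteristic $p$. For every noncritical level $\kappa$ we construct an equivalence
$$D_\kappa(\mathrm{Bun}_G)_U\simeq D_{-\check\kappa}(\mathrm{Bun}_{\check G})_U$$
between derived categories of twisted crystalline D-modules, localized to an open subset $U$ of the Hitchin base. If $p$ exceeds the Coxeter number, $U$ is the transversal locus. If $p$ is large, $U$ is the whole elliptic locus, singular fibers included. Such an equivalence was known only for $\mathrm{GL}_N$, at non-integral levels, over the locus of smooth spectral curves. The proof uses the restricted structure on a Kac–Moody extension and the affine Harish-Chandra center in characteristic $p$.

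## 1. Introduction

### 1.1. Overview

**1.1.1.** Dhillon and Losev [DL] identified the Harish-Chandra center of an affine vertex algebra in characteristic $p$ with functions on opers for the Langlands dual group. At a non-integral level, the $p$-center of the same algebra consists of functions on connections for the group itself. One of their stated motivations is a modular quantum geometric Langlands program. The global goal of that program is an equivalence between twisted D-modules on $\mathrm{Bun}_G$ and on $\mathrm{Bun}_{\check G}$. We prove it over the elliptic locus.

**1.1.2.** Let $k$ be algebraically closed of characteristic $p$, and let $X/k$ be a smooth projective curve of genus $g\geqslant2$. Let $G$ be almost simple, with Coxeter number $h<p$ and Killing form $\kappa_{\mathfrak g}$. Levels $\kappa=c\kappa_{\mathfrak g}$ are shifted so that $0$ is critical. We call $\kappa$ *integral* if $c\in\mathbb F_p$. For $\kappa\ne0$, the dual form on the Cartan subalgebra defines a level $\check\kappa$ for $\check G$.

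**1.1.3.** Twisted crystalline differential operators on $\mathrm{Bun}_G$ localize over the Frobenius twist of a twisted cotangent stack. This is the stack of Higgs bundles for integral $\kappa$, and the stack $\mathrm{Loc}_G$ of local systems otherwise. Both map to a Hitchin base $B$. Let $B^\circ\subset B^{ell}\subset B$ be the locus of sections transversal to the discriminant, and the elliptic (anisotropic) locus.

Over an open $U\subset B^{ell}$ the differential operators form an Azumaya algebra. As in [BB, T, CZ2], we write $D_\kappa(\mathrm{Bun}_G)_U$ for the bounded derived category of its coherent modules.

**Theorem 1.1.4.** *There is a constant $p_0=p_0(G,g)$ with the following property. Suppose that $U=B^\circ$ and $p>h$, or that $U=B^{ell}$ and $p\geqslant p_0$.*

1. *For every $\kappa\neq0$ there is an equivalence, linear over the Hitchin base,*
$$D_\kappa(\mathrm{Bun}_G)_U\simeq D_{-\check\kappa}(\mathrm{Bun}_{\check G})_U .$$
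*For non-integral $\kappa$, its kernel is a twisted maximal Cohen–Macaulay sheaf of rank one on the Frobenius twist of $\mathrm{Loc}_G\times_U\mathrm{Loc}_{\check G}$.*
2. *At the critical level, $D_0(\mathrm{Bun}_G)_U\simeq D^b\mathrm{Coh}(\mathrm{Loc}_{\check G}|_U)$.*

We prove nothing outside the elliptic locus, we do not make $p_0$ explicit, and we do not check the Whittaker normalization.

### 1.2. Earlier work

At the critical level and over $B^\circ$, the equivalence is due to Bezrukavnikov and Braverman [BB] for $\mathrm{GL}_N$, and to Chen and Zhu [CZ2] in general. Groechenig [G] reached the elliptic locus for $\mathrm{GL}_N$ using Arinkin's autoduality [A].

The closest earlier result is Travkin's [T]. It treats $\mathrm{GL}_N$ at non-integral levels, over smooth spectral curves, for $p$ large relative to $N$ and $g$. Travkin lists general groups, singular spectral curves and integral levels as open problems. Theorem 1.1.4 addresses all three. Over $\mathbb C$, the preprint [O] treats irrational levels; we make no use of it.

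### 1.3. Approach

**1.3.1.** We place all the categories in a two-parameter family and prove one duality for the family (Theorem 2.4.1). Its kernel is a splitting of a gerbe.

We follow Travkin in describing gerbes by extended curvature, and in comparing the determinant bundle with a one-form built from the Deligne–Illusie class. He proved that comparison for $\mathrm{GL}_N$ by a global transversality argument. We give a local proof, valid for every group and curve. We then build the kernel from Deligne pairings on the cameral cover. This gives a prime-to-$p$ multiple of the kernel, which is enough because the gerbes are $p$-torsion.

**1.3.2.** Over singular fibers we need the untwisted duality of Hitchin systems as an input. It is due to Donagi–Pantev [DP] and Chen–Zhu [CZ2] over $B^\circ$. Beyond $B^\circ$, see [A, FHR, To] for type A and [AF] for a partial transform. We know no published source in the generality we need, so we include a proof.

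The point is to show that the Poincaré sheaf is Cohen–Macaulay. A quotient of the critical vacuum module is free over the $p$-center, hence Cohen–Macaulay over the $p$-center and the Harish-Chandra center together. We show that it is a local model for the Poincaré sheaf. The quotient is the irregular Gaudin algebra of [FFT], and the use of opers in characteristic $p$ is suggested by [BT]. The final support argument is Arinkin's.

### 1.4. Organization of the paper

Section 2 defines the family and deduces Theorem 1.1.4 from its duality. Sections 3 and 4 prove that duality, and complete the case $U=B^\circ$. Section 5 studies nodal Higgs fields, Section 6 constructs the local model, and Section 7 treats singular fibers.

## 2. A two-parameter family of categories

### 2.1. Hitchin systems

**2.1.1.** Let $F:X\to X'$ be the relative Frobenius. Identify $\mathfrak t$ with $\check{\mathfrak t}=\mathfrak t^*$ by $\kappa_{\mathfrak g}$. Then $\kappa_{\check{\mathfrak g}}=m\kappa_{\mathfrak g}^{-1}$ with $m\in\mathbb F_p^\times$. Write $\chi$ for the maps from $\mathfrak g$ and $\check{\mathfrak g}$ to $\mathfrak c=\mathfrak t/W$.

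Let $B$ be the Hitchin base of $X'$, of dimension $d$. Let $M,\check M$ be the stacks of Higgs bundles on $X'$, and $P,\check P$ the Picard stacks acting on them. All stacks are restricted to $U$, and $Y=M\times_U\check M$. A Kostant section identifies $P$ with the locus $M^{reg}$ of everywhere regular Higgs fields. Write $Z,\check Z$ for the centers of $G,\check G$. The components $M^\gamma$ are indexed by the characters $\gamma$ of $\check Z$.

**2.1.2.** For $b\in B^\circ$, the fiber $M^\gamma_b$ is a $Z$-gerbe over a torsor under an abelian variety $A_b$. A line bundle on $M^\gamma_b\times\check M^{\check\gamma}_b$ has a *mixed class* in $\mathrm{Hom}(\check A_b,A_b^\vee)$.

Over $B^\circ$, Chen and Zhu [CZ2, §3] construct a Poincaré biextension $\mathcal P$ on $Y$ whose Fourier–Mukai transform is an equivalence. Up to sign, $Z$ and $\check Z$ act on it by $\check\gamma$ and $\gamma$. By construction, the natural map $\check\jmath$ from $\check P_b$ to $\check T$-bundles on the cameral curve is dual to the norm map $\mathrm{Nm}$ from $T$-bundles to $P_b$, and vice versa.

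A regular Higgs bundle $E$ gives line bundles $\mathcal L_\lambda$, $\lambda\in X^*(T)$, on the cameral curve. For dual bases $\lambda_i,\lambda^i$, form the product of Deligne pairings $\langle E,\check E\rangle=\bigotimes_i\langle\mathcal L_{\lambda_i},\check{\mathcal L}_{\lambda^i}\rangle$. Since $\mathrm{Nm}\circ\jmath=|W|$,
$$\langle E,\check E\rangle\ \text{ has the mixed class of }\ \mathcal P^{\pm|W|}.\tag{2.1}$$

**2.1.3.** Over $B^{ell}$ we use the following facts. Here $\delta(b)$ is the dimension of the affine part of $P_b^0$.

- **(H1)** $M$ is a smooth Deligne–Mumford stack, proper and flat over $U$. Its fibers are reduced, $M^{reg}$ is dense in each, and $\pi_0(P_b)$ is finite.
- **(H2)** The locus $\delta\geqslant j$ has codimension at least $j$.
- **(H3)** Outside codimension two in $U$, the fibers $M_b^\gamma$ are irreducible. Outside codimension two in $M$, the stabilizers equal $Z$.

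In characteristic zero, see [Fa] and [N, §§4.10, 4.16, 6.1] for (H1), and [N2, AF] for (H2). Extra components in (H3) occur only over the Hitchin bases of proper endoscopic groups $H$ [N, §§4.10, 6.3], which have codimension $(g-1)(\dim G-\dim H)\geqslant2$. The loci with extra automorphisms are symplectic, so have even codimension. All these conditions are constructible on the universal curve over $\mathbb Z$, so they hold for $p\geqslant p_0$.

Thus $Y$ is a normal local complete intersection. By (H3), its divisors over $U\setminus B^\circ$ are, on each component, pulled back from $U$. So $\mathcal P$ has a reflexive extension $\bar{\mathcal P}$, unique up to isomorphism. We abbreviate "maximal Cohen–Macaulay" to MCM.

**Proposition 2.1.4.** *The sheaf $\bar{\mathcal P}$ is MCM. Both $\bar{\mathcal P}$ and its dual define equivalences $D^b(M)\simeq D^b(\check M)$.*

For $U=B^\circ$ this is the theorem of Chen and Zhu. The case $U=B^{ell}$ is proved in Sections 5–7.

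### 2.2. Gerbes

We recall notions from [T, §2]. On a smooth stack $S$, the map
$$\wp:\Omega^1\to\Omega^1/d\mathcal O,\qquad f\,dg\mapsto(f^pg^{p-1}-f)\,dg,$$
is surjective in the étale topology, and its kernel consists of the logarithmic forms. A line bundle $L$ with a connection of local form $\eta$ has *extended curvature* $\mathrm{cv}(L)=\wp(\eta)$.

For a section $\alpha$ of $\Omega^1/d\mathcal O$, the line bundles with connection and $\mathrm{cv}=\alpha$ form a $\mathbb G_m$-gerbe $\mathcal G(\alpha)$ on $S^{(1)}$. It is additive in $\alpha$. As $k$ is perfect, we identify $S^{(1)}$ with $S$ as an abstract stack. Then $L$ defines a $\mathcal G(\mathrm{cv}L)$-twisted line bundle $L^\flat$ with $(L^\flat)^{p}\cong L$.

### 2.3. The determinant connection and the form $\Theta$

**2.3.1.** Fix a point of $X$ with coordinate $t$ and formal disc $D$. Let $X_0$ be its complement, and put $u=t^p$.

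The Tate extension of $\mathrm{SL}_N(\!(t)\!)$ descends to the line bundle $\mathrm{Det}(V)=\det R\Gamma(X,V)^{\pm1}$ on $\mathrm{Bun}_{\mathrm{SL}_N}$. A connection $\partial_t+A$ on the punctured disc gives the splitting $\xi\mapsto\mathrm{Res}\,\mathrm{tr}(A\xi)\,dt$ of the affine Lie algebra, equivariantly for gauge transformations. Applying this splitting to the Maurer–Cartan form gives a connection on $\mathrm{Det}(V)$, for any family $V$ of local systems.

Explicitly, suppose $V$ is glued from trivial bundles by a product of elementary matrices $1+q_ie_i$. Let $A_D=A^{(0)},A^{(1)},\dots,A^{(l)}=A_0$ be the successive gauge transforms of the connection. The canonical lifts of the root subgroups trivialize $\mathrm{Det}(V)$, and the connection form is
$$\eta=\sum_i\mathrm{Res}_t\ \mathrm{tr}(A^{(i)}e_i)\,d_Sq_i\ dt.\tag{2.2}$$

Put $\mathcal L_G=\mathrm{Det}(\mathfrak g_E)$. This connection identifies $\mathrm{Loc}_G$ with the twisted cotangent stack of $\mathcal L_G$. For $c\notin\mathbb F_p$, differential operators twisted by $\mathcal L_G^c$ correspond to the gerbe $\mathcal G(\pm c\cdot\mathrm{cv}\,\mathcal L_G)$, with a universal sign [T, §2]. Changing the signs of both levels does not affect Theorem 1.1.4, so we take the sign to be minus. The critical shift changes $c$ by an element of $\mathbb F_p$, which is a Morita equivalence.

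**2.3.2.** Put $\zeta_D=t^{p-1}dt\otimes\partial_u$. Choose $\zeta_0\in\Gamma(X_0,\Omega_X\otimes F^*T_{X'})$ whose image under the Cartier operator is $1$. Then $\zeta_0-\zeta_D=d\mathsf f$ on the punctured disc. These data define a class $\mathsf e\in H^1_{dR}(X,F^*T_{X'})$.

Let $V$ be a family of local systems over $S$, and let $\varphi$ be a horizontal section of $\mathrm{End}V\otimes F^*\Omega_{X'}$. A tangent vector to $S$ has a deformation class $v\in H^1_{dR}(X,\mathrm{End}V)$. Define a one-form on $S$ by
$$\Theta(V,\varphi)(v)=\int_X\mathsf e\cup\mathrm{tr}(\varphi v).$$
It is $k$-linear in $\varphi$ and additive in exact sequences of pairs $(V,\varphi)$. If $V$ is glued by $g$, so that $A_0=g\cdot A_D$, then
$$\Theta(V,\varphi)=\mathrm{Res}\big(\mathsf f\,\mathrm{tr}(\varphi\,d_SA_0)+\zeta_D\,\mathrm{tr}(\varphi\,g^{-1}d_Sg)\big).\tag{2.3}$$

### 2.4. Main result

For $a\in k$, let $\mathcal M_a$ classify triples $(E,\nabla,\phi)$. Here $(E,\nabla)$ is a $G$-local system on $X$, the section $\phi$ of $\mathfrak g_E\otimes F^*\Omega_{X'}$ is horizontal, and the $p$-curvature equals $a\phi$. Thus $\mathcal M_a=\mathrm{Loc}_G$ for $a\ne0$, and $\mathcal M_0=M$. The invariants of $\phi$ give a map $\mathcal M_a\to B$.

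By [CZ1], $\mathcal M_a^{reg}$ is a $P$-torsor and $\mathcal M_a\cong\mathcal M_a^{reg}\times^PM$. So $\mathcal M_a$ is isomorphic to $M$ étale locally on $U$. The torsor classifies flat torsors for the regular centralizer with prescribed $p$-curvature. Their $p$-th powers have zero $p$-curvature, which gives a map $[p]:\mathcal M_a^{reg}\to P$ covering multiplication by $p$.

Put $\Theta=\Theta(\mathfrak g_E,\mathrm{ad}\,\phi)$ on $\mathcal M_a$ and $\check\Theta=m^{-1}\Theta(\check{\mathfrak g}_E,\mathrm{ad}\,\phi)$ on $\check{\mathcal M}_a$. Let $\mathcal C_G(a_1,a_2)$ be the bounded derived category of $\mathcal G(a_2\Theta)$-twisted coherent sheaves on $\mathcal M_{a_1}$. Define $\mathcal C_{\check G}$ in the same way, using $\check\Theta$.

**Theorem 2.4.1.** *For all $a_1,a_2\in k$ there is a $U$-linear equivalence $\mathcal C_G(a_1,-a_2)\simeq\mathcal C_{\check G}(a_2,a_1)$. Its kernel is a twisted MCM sheaf of rank one.*

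*Proof of Theorem 1.1.4.* Theorem 3.1.1 below gives $\mathrm{cv}\,\mathcal L_G=a\Theta$ on $\mathcal M_a$ and $\mathrm{cv}\,\mathcal L_{\check G}=ma\check\Theta$ on $\check{\mathcal M}_a$.

Let $c\notin\mathbb F_p$. Then $D_\kappa(\mathrm{Bun}_G)_U=\mathcal C_G(1,-c)$. Since $-\check\kappa=-(mc)^{-1}\kappa_{\check{\mathfrak g}}$, we also have $D_{-\check\kappa}(\mathrm{Bun}_{\check G})_U=\mathcal C_{\check G}(c,1)$. Theorem 2.4.1 applies directly.

For integral levels, apply the constructions to the curve whose Frobenius twist is the given one. By (2.3), $\Theta$ is the Liouville form on $\mathcal M_0$. So for $a\ne0$, the category $\mathcal C_G(0,a)$ is that of untwisted D-modules [BB], after rescaling the Higgs field. Part (2) is then the equivalence $\mathcal C_G(0,-1)\simeq\mathcal C_{\check G}(1,0)$.

Tensoring with powers of $\mathcal L^\flat_G$ or $\mathcal L^\flat_{\check G}$ shows that the categories depend on $a_2$ only modulo $\mathbb F_pa_1$. For $c\in\mathbb F_p^\times$ we obtain
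$$\mathcal C_G(0,-1)\simeq\mathcal C_{\check G}(1,0)\simeq\mathcal C_{\check G}(1,c)\simeq\mathcal C_G(c,-1)\simeq\mathcal C_G(c,0)\simeq\mathcal C_{\check G}(0,c).$$
This proves (1) at integral levels. ∎

## 3. The extended curvature of the determinant bundle

### 3.1. Main result

**Theorem 3.1.1.** *Let $V$ be a family of $\mathrm{SL}_N$-local systems over a smooth stack $S$, with $p$-curvature $\psi$. Then $\mathrm{cv}(\mathrm{Det}V)$ is the class of $\Theta(V,\psi)$ in $\Omega^1/d\mathcal O$.*

We test the identity on arcs $\mathrm{Spec}\,k[[s]]\to S$, and use a Kac–Moody extension in the variable $s$.

### 3.2. A restricted extension

Put $K=k(\!(t)\!)$ and $K_s=K[s]/(s^{p+1})$. A subscript $i$ denotes the coefficient of $s^i$. Let $\hat{\mathfrak f}=\mathfrak{sl}_N(K_s)\oplus K\mathbf 1$ be the central extension with cocycle $\mathrm{tr}(\partial_sy\cdot y')_{p-1}$.

For $x$ in the Chevalley basis we have $\mathrm{ad}(xs^n)^p=\mathrm{ad}(x^ps^{np})$. Indeed the central terms vanish, because $\mathrm{tr}(x[x,\cdot])=0$ and $\partial_ss^{np}=0$. By Jacobson's theorem there is a unique restricted structure with $(xs^n)^{[p]}=x^ps^{np}$ and $\mathbf 1^{[p]}=0$.

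An element $g\in\mathrm{SL}_N(K_s)$ acts by the Lie algebra automorphism
$$\hat gy=gyg^{-1}+\mathrm{tr}(\xi y)_{p-1}\mathbf 1,\qquad\xi=g^{-1}\partial_sg.$$

**Lemma 3.2.1.** *We have $\hat g(y^{[p]})-(\hat gy)^{[p]}=\mathrm{tr}(\xi y)_0^p\,\mathbf 1$.*

*Proof.* Let $\epsilon_g(y)\mathbf 1$ be the difference of the two sides. It is additive and $p$-semilinear in $y$, and satisfies $\epsilon_{gg'}(y)=\epsilon_g(g'yg'^{-1})+\epsilon_{g'}(y)$.

*Step 1.* The function $\epsilon_g$ vanishes for monomial $g$. This is clear for signed permutation matrices. For diagonal $g$, check it on the basis: the only nontrivial case is the identity $\xi_{p-1}=\xi_0^p$ for logarithmic derivatives.

*Step 2.* Let $e,f$ be opposite matrix units and $g=1+qe$. Then $\epsilon_g$ kills every basis vector other than the $fs^n$, since the computation takes place in a subalgebra on which the cocycle vanishes. It remains to treat $y\in K_sf$. By the cocycle identity we may assume that $q$ is a unit.

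Put $g'=1-q^{-1}f$. The matrix $w=gg'g$ is monomial, and $wgw^{-1}=g'$. The elements $gyg^{-1}$ and $wyw^{-1}\in K_se$ have the same $e$-component. Expanding $\epsilon_w(y)=0$ therefore gives $\epsilon_g(y)+\epsilon_{g'}(wyw^{-1})=0$. Conjugating by $w$ gives $\epsilon_{g'}(wyw^{-1})=\epsilon_g(y)$. As $p$ is odd, $\epsilon_g(y)=0$.

Elementary matrices generate $\mathrm{SL}_N(K_s)$, so we are done. ∎

### 3.3. Proof of Theorem 3.1.1

*Step 1.* A one-form is locally exact if, on every arc, its coefficient of $s^{p-1}ds$ vanishes. Indeed, the arcs with two coordinates proportional to $s$ and $s^{p-1}$ show that the form is closed. For a closed form this coefficient computes the Cartier operator. So, on each arc, we must show
$$\Theta(V,\psi)_{p-1}=\eta_0^p-\eta_{p-1}.$$
We work modulo $s^{p+1}$, where $V$ is trivial on $X_0$ and on $D$.

*Step 2.* Adjoin $\partial_t$ to $\hat{\mathfrak f}$, with $\partial_t^{[p]}=0$. For $A\in\mathfrak{sl}_N(K_s)$ write
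$$(\partial_t+A)^{[p]}=\psi+\Xi(A)\mathbf 1.$$
This is the $p$-curvature of $A$ regarded as an $\hat{\mathfrak f}$-valued connection. So $\Xi(A_0)$ and $\Xi(A_D)$ are regular sections of $F^*\Omega_{X'}$ on $X_0$ and on $D$. Since $\partial_t+A$ commutes with its $p$-th power,
$$\partial_t\Xi(A)=-\mathrm{tr}(\psi\,\partial_sA)_{p-1}.\tag{3.1}$$

*Step 3.* For $g=1+qe$, extend $\hat g$ by $\hat g\partial_t=\partial_t-e\,\partial_tq$. This is an automorphism, and $(\hat g\partial_t)^{[p]}=0$. We have
$$\hat g(\partial_t+A)=\partial_t+g\cdot A+a_{p-1}\mathbf 1,\qquad a=\mathrm{tr}(Ae)\,\partial_sq.$$
The difference in Lemma 3.2.1 is additive, so the lemma applies to $\partial_t+A$. It gives
$$\Xi(A)-\Xi(g\cdot A)+\mathrm{tr}(\psi\xi)_{p-1}=a_0^p+\partial_t^{p-1}a_{p-1}.\tag{3.2}$$

*Step 4.* Sum (3.2) over the elementary factors of the gluing matrix, multiply by $\zeta_D$, and take the residue. By (2.2), the right side becomes $\eta_0^p-\eta_{p-1}$.

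On the left, $\zeta_D\Xi(A_D)$ is regular, and $\zeta_0\Xi(A_0)$ has zero residue by the residue theorem. Hence, by (3.1),
$$-\mathrm{Res}\,\zeta_D\Xi(A_0)=\mathrm{Res}\,\Xi(A_0)\,d\mathsf f=\mathrm{Res}\,\mathsf f\,\mathrm{tr}(\psi\,\partial_sA_0)_{p-1}.$$
By (2.3), the left side is $\Theta(V,\psi)_{p-1}$. ∎

## 4. The kernel

In this section we deduce Theorem 2.4.1 from Proposition 2.1.4. Let $S$ be the part of $\mathcal M_{a_1}\times_U\check{\mathcal M}_{a_2}$ over $B^\circ$.

### 4.1. Abelianization of $\Theta$

Let $\pi:\tilde X\to X\times S$ be the Frobenius pullback of the cameral cover, and let $\tau$ be the tautological section of $\mathfrak t\otimes\pi^*F^*\Omega_{X'}$. The algebra $\pi_*\mathcal O$ has a canonical connection along $X$.

Since $\phi$ is regular and horizontal, $\pi^*E$ has a horizontal Borel reduction. It gives line bundles $\mathcal L_\lambda$ with connection and $p$-curvature $a_1\lambda(\tau)$. Likewise $\check{\mathcal L}_{\check\lambda}$ has $p$-curvature $a_2\check\lambda(\tau)$.

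For a line bundle with connection $\mathcal L$ on $\tilde X$ and a horizontal section $\varphi$ of $\pi^*F^*\Omega_{X'}$, put
$$\tilde\Theta(\mathcal L,\varphi)=\Theta(\pi_*\mathcal L,\varphi)-\Theta(\pi_*\mathcal O,\varphi).$$

**Lemma 4.1.1.** *The form $\tilde\Theta$ is additive in $\mathcal L$ and linear in $\varphi$. Moreover,*
$$\sum_i\tilde\Theta(\mathcal L_{\lambda_i},\lambda^i(\tau))=|W|\Theta,\qquad\sum_i\tilde\Theta(\check{\mathcal L}_{\lambda^i},\lambda_i(\tau))=|W|\check\Theta.$$

*Proof.* Trivialize $\mathcal L$ locally over $X$. The transition matrices of $\pi_*\mathcal L$ are those of $\pi_*\mathcal O$ times multiplication operators. Its connection matrices are those of $\pi_*\mathcal O$ plus multiplication operators. All these operators commute with $\varphi$ and with each other. So the cocycle $\mathrm{tr}(\varphi v)$ is that of $\pi_*\mathcal O$ plus a term additive in $\mathcal L$.

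The local system $\mathfrak g_E\otimes\pi_*\mathcal O$ is filtered by the $\pi_*\mathcal L_\alpha$, where $\alpha$ runs over the weights of $\mathfrak g$. On these, $\mathrm{ad}\,\phi$ acts by $\alpha(\tau)$. As $\mathrm{tr}\,\mathrm{ad}\,\phi=0$ and $\sum\alpha=0$, we get $|W|\Theta=\sum_\alpha\tilde\Theta(\mathcal L_\alpha,\alpha(\tau))$. Now use $\sum\alpha\otimes\alpha=\kappa_{\mathfrak g}$. The second formula follows in the same way from $\kappa_{\check{\mathfrak g}}=m\kappa_{\mathfrak g}^{-1}$. ∎

### 4.2. Proof of Theorem 2.4.1

*Step 1.* Put $\mathsf D(\mathcal L)=\mathrm{Det}(\pi_*\mathcal L\oplus(\pi_*\mathcal L)^*)$, a line bundle with connection on $S$. Define
$$\mathcal Q=\bigotimes_i\mathsf D(\mathcal L_{\lambda_i}\otimes\check{\mathcal L}_{\lambda^i})\otimes\mathsf D(\mathcal L_{\lambda_i})^{-1}\otimes\mathsf D(\check{\mathcal L}_{\lambda^i})^{-1}\otimes\mathsf D(\mathcal O).$$
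By Theorem 3.1.1, $\mathrm{cv}\,\mathsf D(\mathcal L)=2\Theta(\pi_*\mathcal L,\psi_{\mathcal L})$. Lemma 4.1.1 then gives
$$\mathrm{cv}\,\mathcal Q=2|W|\,(a_2\Theta+a_1\check\Theta).$$

*Step 2.* By Serre duality, $\mathcal Q$ has the mixed class of the Deligne pairing on $\tilde X$ raised to the power $\pm2$. The stacks $P$ and $\check P$ act through Frobenius pullback, which multiplies the pairing by $p$. By (2.1), after inverting $\mathcal P$ if necessary, $\mathcal Q^\flat$ has the mixed class of $\mathcal P^{2|W|}$.

The untwisted line bundle $\mathcal R=([p]\times[p])^*\mathcal P$ has the mixed class of $\mathcal P^{p^2}$. Choose integers $i,j$ with $2|W|i+p^2j=1$ and $i$ divisible by $|Z||\check Z|$. Put
$$\mathcal K=(\mathcal Q^\flat)^i\otimes\mathcal R^j.$$
It is twisted by $\mathcal G(a_2\Theta+a_1\check\Theta)$ and has the mixed class of $\mathcal P$. Extend it to a twisted reflexive sheaf $\bar{\mathcal K}$ on $\mathcal M_{a_1}\times_U\check{\mathcal M}_{a_2}$.

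*Step 3.* It suffices to prove the theorem étale locally on $U$. So identify the two stacks with $M$ and $\check M$, and choose regular sections of all components along which the gerbes are trivial.

On $M^\gamma\times_U\check M^{\check\gamma}$, restrict $\mathcal K\otimes\mathcal P^{-1}$ to the sections. This gives twisted line bundles $\mathcal N$ and $\check{\mathcal N}$ on the two factors over $B^\circ$. They extend over $U$, because the factors are smooth. By the seesaw principle and (H3), after shrinking the base,
$$\bar{\mathcal K}\cong\bar{\mathcal P}\otimes(\mathcal N\boxtimes\check{\mathcal N}).$$
In particular $\bar{\mathcal K}$ is MCM.

*Step 4.* The bundles $\mathcal N,\check{\mathcal N}$ may depend on both $\gamma$ and $\check\gamma$. However, $Z$ acts trivially on $\mathcal Q^i$, and $p^2j\equiv1$ modulo $|Z|$. So the $Z$-weight of $\mathcal N^p$ is independent of $\check\gamma$. Symmetrically, the $\check Z$-weight of $\check{\mathcal N}^p$ is independent of $\gamma$.

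Decompose each category into blocks, by component and central weight. The transform of $\bar{\mathcal P}$ matches the blocks bijectively. By the last paragraph, so does the transform of $\bar{\mathcal K}$. On each block the two differ by tensor products with twisted line bundles. Proposition 2.1.4 finishes the proof. ∎

## 5. Nodal Higgs fields

From now on $U=B^{ell}$ and $p$ is large. We use Grothendieck's theorem that local complete intersections of dimension at least four are parafactorial [SGA2, XI.3.13], in the following form.

**(Par)** *On a normal local complete intersection, two reflexive rank one modules are isomorphic if they are isomorphic at all primes of height at most three.*

### 5.1. Germs

A *germ* is a generically regular semisimple element $\phi\in\mathfrak g[[u]]$. Let $\Lambda$ be a complete local ring, and let $b\in\mathfrak c(\Lambda[[u]])$ lift $\chi(\phi)$. Let $\mathrm{Def}(\phi,b)$ be the groupoid of lifts of $\phi$ with invariants $b$, up to conjugation, over Artinian $\Lambda$-algebras. Its tangent space is finite dimensional, so it has a hull.

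**Lemma 5.1.1.** *Let a generically regular semisimple Higgs bundle on a projective curve be irregular exactly at $z_1,\dots,z_l$. Its deformations with prescribed invariants are formally smooth over the product of the groupoids $\mathrm{Def}$ at the $z_i$.*

*Proof.* Away from the $z_i$, Higgs bundles with given invariants are torsors for the regular centralizer, a smooth group scheme. So they lift on affine open sets, and isomorphisms lift on punctured discs. Now glue. ∎

### 5.2. Conifold points

Call $b\in\mathfrak c[[u]]$ *nodal* if $b(0)$ is a smooth point of the discriminant and the discriminant vanishes on $b$ to order exactly two. Then $b=\chi(\eta)$ with $\eta\in\mathfrak t[[u]]$, and one pair of roots $\pm\alpha$ vanishes at $\eta(0)$.

Deformations can be conjugated into the Levi subalgebra of $\alpha$, where the central component is determined by $b$. By the Morse lemma, the $\mathfrak{sl}_2$-component has determinant $-(v^2+\Delta)$, for a coordinate $v$ and some $\Delta\in\Lambda$. An irregular germ is conjugate to $\eta$, and its deformations have $\mathfrak{sl}_2$-component conjugate to
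$$\begin{pmatrix}v&x\\y&-v\end{pmatrix},\qquad x,y\in\Lambda,\quad xy=\Delta.$$
The hull is $\Lambda[[x,y]]/(xy-\Delta)$.

If $(g_{ij})$ conjugates one such matrix to another, then modulo $v$ we have $g_{11}x=x'g_{22}$ and $g_{22}y=y'g_{11}$, with $g_{11},g_{22}$ units. So the ideals $(x)$ and $(y)$ are invariant under conjugation, even over $\Lambda[[t]]$ with $t^p=u$. They are also unchanged if the matrix is multiplied by a unit, since $x$ generates the ideal modulo which it can be made lower triangular.

An irregular $\check{\mathfrak g}$-germ with the same invariants gives $\check x,\check y$ with $\check x\check y=\Delta$. Here we use the same $\eta$ and the coroot of $\alpha$. A *conifold point* of a family of such pairs is a point at which these functions make the base formally smooth over $\{xy=\check x\check y\}$. Put
$$\mathcal I_+=(x,\check x)\cong(y,\check y),\qquad\mathcal I_-=(x,\check y)\cong(y,\check x).$$
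These modules do not depend on the choice of $\eta$ and $\alpha$. They are the two generators of the class group $\mathbb Z$, and the only non-free MCM modules of rank one. At a non-closed point, we apply these notions after strict completion, expanding the germs around the node.

### 5.3. The Poincaré sheaf in codimension three

**Proposition 5.3.1.** *Every singular point of $Y$ of codimension at most three is a conifold point, with both Higgs fields regular away from the node. There is a sign $\varepsilon$ such that $\bar{\mathcal P}\cong\mathcal I_\varepsilon$ at all these points.*

*Proof. Step 1.* Call a 2-jet in $\mathfrak c$ *bad* if it is not nodal and comes from an irregular germ. Bad jets have codimension at least three. Indeed, if $b(0)$ is a smooth point of the discriminant, the discriminant must vanish to order three. Otherwise $b(0)$ lies in codimension two, and the derivative $b'(0)$ lies in the image of $d\chi$ at one of finitely many irregular conjugacy classes. That image is a proper subspace.

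By Riemann–Roch, $B$ surjects onto the 2-jets at each point of the curve. The exceptions are Weierstrass points in genus two, where the image is a hyperplane. So the points of $B$ with a bad jet have codimension at least two.

*Step 2.* At a singular point of $Y$, both fields are irregular somewhere. By (H1), a singular point of codimension at most three lies over a point $b$ of codimension one. Each point of the curve admitting an irregular germ contributes at least $1$ to $\delta(b)$. By (H2) there is exactly one such point, and by Step 1 it is nodal. Smoothness of $M$ forces $\Delta$ to be a uniformizer at $b$. Now apply Lemma 5.1.1.

*Step 3.* By (2.1), seesaw and (H3), some positive power of $\langle E,\check E\rangle\otimes\bar{\mathcal P}^{\mp|W|}$ is a product of line bundles from $M$ and $\check M$. So it suffices to show that the pairing has local class $|W|\,[\mathcal I_+]$.

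The cameral curve has $|W|/2$ nodes, each of the form $z^2=v^2+\Delta$. The $z$-eigenline of the matrix in 5.2 is spanned by $(x,z-v)$ or by $(z+v,y)$. The sum of its coordinates vanishes on the section
$$\mathsf d=\{z-v=-x,\ z+v=-y\}.$$
Near the node belonging to a root $\beta$, we therefore have $\mathcal L_\lambda\cong\mathcal O(-\langle\lambda,\beta^\vee\rangle\mathsf d)$ and $\check{\mathcal L}_{\check\lambda}\cong\mathcal O(-\langle\beta,\check\lambda\rangle\check{\mathsf d})$.

After these divisors are removed, both line bundles extend over the irregular locus. A Deligne pairing in which one argument extends in this way, and the other extends or is $\mathcal O(\mathsf d)$ or $\mathcal O(\check{\mathsf d})$, has trivial local class. So each node contributes $\langle\beta,\beta^\vee\rangle=2$ times the divisor $\mathsf d\cap\check{\mathsf d}=\{x=\check x,\ y=\check y\}$. The ideal of this divisor is isomorphic to $\mathcal I_-$, so its class is $[\mathcal I_+]$. ∎

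## 6. A local model from the Harish-Chandra center

Here we take $G$ simply connected, which does not affect germs.

### 6.1. Opers and their $p$-curvature

Let $\check{\mathfrak g}=\bigoplus\check{\mathfrak g}_j$ be the principal grading and $f\in\check{\mathfrak g}_{-1}$ a principal nilpotent. Opers are the connections $\partial_t+f+\sum v_i(t)e_i$ with values in the Kostant slice. Let $I_i$, of degree $d_i$, be the corresponding invariant polynomials. Miura opers are the connections $\partial_t+f+\nu(t)$ with $\nu\in\mathfrak t[[t]]$.

Fix a regular $\mu\in\mathfrak t(\mathbb F_p)$ and an even integer $n\geqslant4p$. We use the following affine spaces:

- $\mathfrak g_n\supset\mathfrak t_n$, the polynomials $\mu u^n+(\text{lower terms})$;
- $B_n$, the tuples of polynomials $I_i(\mu)u^{nd_i}+(\text{lower terms})$;
- $\mathrm{Op}_n$, the opers with $v_i=I_i(\mu)t^{nd_i}+(\text{lower terms})$;
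- $\mathrm{Mi}_n$, the Miura opers with $\nu=\mu t^n+(\text{lower terms})$.

**Lemma 6.1.1.** *Let $(H,\mathsf O)$ be $(\check G,\mathrm{Op}_n)$ or $(\check B^-,\mathrm{Mi}_n)$. Every $H$-connection on the disc has a frame, given by polynomial formulas, in which its $p$-curvature $\psi$ lies in $\mathfrak h[[u]]$. If $n\geqslant pl$, the map*
$$H(k[u]/u^l)\times\mathsf O\to\mathfrak h[u]/u^l,\qquad(g,\sigma)\mapsto\mathrm{Ad}(g)\psi(\sigma),$$
*is smooth and surjective.*

*Proof. Step 1.* For $p\nmid j$, a gauge transformation $1+xt^j+\cdots$ removes the coefficient of $t^{j-1}$. This brings any connection to the form $\partial_t+t^{p-1}\xi(u)$, and the map from connections to $\xi$ is smooth and surjective on jets.

A gauge transformation between two such forms is a function of $u$. Indeed, its lowest term $t^j$ with $p\nmid j$ would produce a term $t^{j-1}$ that nothing cancels. Finally, $\psi=-\xi+u^{p-1}\xi^{[p]}$, and $\xi\mapsto\psi$ is an equivariant automorphism of $\mathfrak h[[u]]$.

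*Step 2.* Every $H$-connection is gauge equivalent to one with values in $f+(\mathfrak h\cap\check{\mathfrak b})$. To see this, first make it congruent to $f$ modulo $t^{p-1}$. Give $t^i\check{\mathfrak g}_j$ the degree $i+j$, so that all terms other than $\partial_t+f$ have degree at least $0$.

For $j<0$ the map $\mathrm{ad}f:\check{\mathfrak g}_{j+1}\to\check{\mathfrak g}_j$ is onto. So a term in $t^i\check{\mathfrak g}_j$ can be removed at the cost of terms of higher degree, or of the same degree and larger $j$. This process converges.

Induction on $j$ gives the same statement for first order deformations of a connection that is already in this form. For $H=\check G$, pass to the Kostant slice by Drinfeld–Sokolov gauge fixing. Finally, $\psi$ modulo $u^l$ depends only on the connection modulo $t^{pl}$. ∎

By translation, the lemma applies at every point of the line. In particular, at a node:

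(∗) if $\psi$ is irregular, then $d\check x$ and $d\check y$ are independent on $\mathrm{Op}_n$; if $\psi$ is regular, then $d\Delta\ne0$ on $\mathrm{Op}_n$.

### 6.2. The module

**6.2.1.** For a subalgebra $\mathfrak a\subset\mathfrak g$ write $\mathfrak a_-=t^{-1}\mathfrak a[t^{-1}]$. The critical vacuum module is $\mathcal U=U(\mathfrak g_-)$. Its Harish-Chandra center $\mathfrak z$ is a commutative subalgebra of $\mathcal U$. We use the following facts; see [DL, §§1.3, 5] and [ATV, Theorem 1.3]. For large $p$, (b) also follows by reduction from characteristic zero [Fr, Ch. 8], [Mo, Ch. 13].

(a) $\mathfrak z=k[v_{i,j}]$ is the algebra of functions on opers. The coefficient $v_{i,j}$ of $t^j$ has energy $d_i+j$ and PBW degree $d_i$. Its symbol is the corresponding coefficient of $I_i$.

(b) Let $\mathfrak n,\mathfrak n^{op}$ be the two standard nilradicals, in a suitable order. On elements of weight zero, project $\mathcal U$ to $U(\mathfrak t_-)$ along $\mathfrak n_-\mathcal U$, equivalently along $\mathcal U\mathfrak n^{op}_-$. The restriction to $\mathfrak z$ is the injective Miura pullback. We choose the sign of $\mathfrak g^*\cong\mathfrak g$ to make this so.

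(c) The $p$-center, generated by the $x_{-j}^p-x^{[p]}_{-jp}$, is the algebra of functions of $\phi\in\mathfrak g[[u]]$. The coefficients of $I_i(\phi)$ lie in $\mathfrak z$.

The projection in (b) sends $I_i(\phi)$ to $I_i(\nu^p+\partial_t^{p-1}\nu)$. The $p$-curvature of the Miura oper has the same invariants. Hence $I_i(\phi)=I_i(\psi)$ in $\mathfrak z[[u]]$.

**6.2.2.** Let $\mathcal U_n$ be the quotient of $\mathcal U$ by the relations $x_{-n-1}=\mu(x)$ and $x_{-j}=0$ for $j>n+1$. It is free of rank $p^{n\dim\mathfrak g}$ over $k[\mathfrak g_n]$.

Comparing energy with PBW degree shows that $\mathfrak z\to\mathcal U_n$ factors through $k[\mathrm{Op}_n]$, and that $\chi(\psi)$ maps $\mathrm{Op}_n$ to $B_n$. The coefficients of $I_i(\psi)$ are $v_{i,j}^p$ plus terms of lower PBW degree. So $\mathrm{Op}_n\to B_n$ is finite and flat of degree $p^{\dim B_n}$. Put
$$Y_n=\mathfrak g_n\times_{B_n}\mathrm{Op}_n.$$
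It is a complete intersection, finite and flat over $\mathfrak g_n$. Right multiplication makes $\mathcal U_n$ an MCM sheaf on $Y_n$.

**6.2.3.** The space $\mathfrak g_n$ classifies Higgs bundles on $\mathbb P^1$, twisted by $\mathcal O(n)$, with trivial underlying bundle and a framing at $\infty$ taking $\phi$ to $\mu$. Such framings form a $T$-torsor. So $\mathfrak g_n\to B_n$ is flat, with regular fields dense in the fibers [N, §4.16].

By [N, §4.10], the Picard stack over $b\in B_n$ is connected unless $b$ lifts to $\mathfrak t/W_H$ for a proper reflection subgroup $W_H$. Such $b$ have codimension at least $n$. In particular $Y_n$ is integral, and $\mathcal U_n$ has rank $p^{n|\Phi^+|}$ on it.

**Lemma 6.2.4.** *On the completion of $Y_n$ at any closed point, $\mathcal U_n\cong\mathcal E^{\oplus p^{n|\Phi^+|}}$ for an MCM module $\mathcal E$ of rank one.*

*Proof.* After completion over $k[\mathfrak g_n]$, the right regular module is a sum of indecomposable projectives. Their multiplicities are the dimensions of the simple modules. So it suffices to show that $p^{n|\Phi^+|}$ divides these dimensions.

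The $x_{-j}$ with $j>n/2$ span an abelian ideal of the truncated Lie algebra. A simple module is induced from the stabilizer of a character $\xi$ of this ideal [SF, §5.7]. The pairing $\xi([x_{-i},y_{-j}])$ vanishes for $i+j>n+1$ and equals $\mu([x,y])$ for $i+j=n+1$. As $\mu$ is regular, the stabilizer has codimension at least $(n/2)|\Phi|$. ∎

### 6.3. The class of $\mathcal E$

Let $\Sigma\subset Y_n$ be the locus where $\phi$ is irregular at exactly one point, that point is a node, and $\psi$ is irregular there. By (∗) and Lemma 5.1.1, it consists of conifold points. Write $\Sigma_\alpha$ for the part where the node has the type of a given simple root $\alpha$.

**Proposition 6.3.1.** *There is a sign $\varepsilon'$ such that $\mathcal E\cong\mathcal I_{\varepsilon'}$ at every point of $\Sigma$.*

*Proof. Step 1.* We claim that $\Sigma_\alpha$ is irreducible. By translation, place the node at $0$.

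Consider pairs consisting of an oper $\sigma$ and a minimal parabolic subalgebra of type $\alpha$ whose solvable radical contains $\psi(0)$. By Lemma 6.1.1 they form a smooth variety, proper over the finite jets of opers. The grading by $i+j$ contracts this variety to the fiber over $\partial_t+f$. There $\psi=0$, so the fiber is a partial flag variety. Hence the variety is connected, and so irreducible.

Thus the opers with an irregular node of type $\alpha$ at $0$ form an irreducible locus, of codimension three. Our part of $\Sigma_\alpha$ is smooth over it, by Lemma 5.1.1. Irregular germs with the same nodal invariants are conjugate, so each fiber is open in a homogeneous space for the framed Picard stack. The generic fiber is therefore irreducible, by 6.2.3. This proves the claim.

So $\mathcal E$ has a constant type along $\Sigma_\alpha$: it is free, or $\mathcal I_+$, or $\mathcal I_-$.

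*Step 2.* Choose $\nu\in\mathrm{Mi}_n$ and put $\eta=\nu^p+\partial_t^{p-1}\nu\in\mathfrak t_n$. We require that:

- at $0$ there is a node of type $\alpha$, with $\psi$ irregular;
- every other zero of the discriminant is a node, with $\psi$ regular.

This is possible by Lemma 6.1.1 for $\check B^-$. The jets violating the second condition have codimension at least two, and jets at two distinct points are independent. Let $y_*=(\eta,\sigma(\nu))\in Y_n$.

Near $y_*$, the scheme $Y_n$ is formally smooth over the locus $x_jy_j=\Delta_j$ above $\mathrm{Op}_n$, with one equation for each node. Since $Y_n$ is finite over $\mathfrak g_n$, at most one pair $(x_j,y_j)$ vanishes at a prime of height at most three. By (∗), the singular primes among these lie on $\Sigma_\alpha$.

Use the functions $x,y,\check x,\check y$ of the node at $0$ to define ideals $\mathcal I_\pm$ near $y_*$. They define Cohen–Macaulay divisors, so are reflexive. By (Par), $\mathcal E$ is free, $\mathcal I_+$ or $\mathcal I_-$ at $y_*$, according to its type along $\Sigma_\alpha$.

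*Step 3.* The module $\mathcal E$ is not free at $y_*$. Consider the restriction of $\mathcal U_n$ to $Y^0=\mathfrak t_n\times_{B_n}\mathrm{Op}_n$, which is graded by $T$. Its extreme weight space is spanned over $U(\mathfrak t_-)$ by the product of the $(p-1)$-st powers of all the root vectors of $\mathfrak n_-$. Right multiplication by $\mathfrak n_-$ kills this space. By (b), it is the module $k[\mathrm{Mi}_n]$.

So $k[\mathrm{Mi}_n]$ is a direct summand of $\mathcal U_n|_{Y^0}$. If $\mathcal E$ were free, $\mathrm{Mi}_n$ would be flat over $Y^0$ at $y_*$. Then $Y^0$ would be smooth there, of dimension $\dim\mathfrak t_n$.

But the nonzero covector $d\Delta$ on $B_n$, for the node at $0$, kills the tangent spaces of both $\mathfrak t_n$ and $\mathrm{Op}_n$. Indeed $\Delta$ pulls back to $0$ and to $\check x\check y$. As $\dim\mathrm{Op}_n=\dim B_n$, the tangent space of $Y^0$ has dimension greater than $\dim\mathfrak t_n$. This is a contradiction.

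*Step 4.* The quotient $\mathcal U_n/\mathcal U_n\mathfrak n^{op}_-$ is free over $k[\Pi]$. Here $\Pi$ is the affine space of pairs $(\phi,\nu)$, where $\phi$ takes values in a fixed standard Borel subalgebra and has diagonal part $\nu^p+\partial_t^{p-1}\nu$. By (b), functions on $Y_n$ act through the natural map $\Pi\to Y_n$. So at $y_*$ the pullback of $\mathcal E$ surjects onto $\mathcal O_\Pi$.

On $\Pi$, one of $x,y$ and one of $\check x,\check y$ vanish. Which ones vanish does not depend on the simple root $\alpha$. The other two, say $w$ and $\check w$, have independent differentials, by Lemma 6.1.1.

A surjection from the ideal $(w,\check w)$ onto $\mathcal O_\Pi$ would make one of $w,\check w$ divide the other on $\Pi$, which is impossible. So $\mathcal E$ is not that ideal. By Step 3 it is the other one of $\mathcal I_\pm$, with the same sign for every $\alpha$. ∎

### 6.4. Every germ occurs

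**Lemma 6.4.1.** *Let $b\in B_n$, and let $\phi$ be a germ at $0$ with $\chi(\phi)=b$. Then some $\phi'\in\mathfrak g_n$ over $b$ is conjugate to $\phi$ at $0$ and regular elsewhere.*

*Proof.* Glue $\phi$ to the Kostant section. This is possible because tori over $k(\!(u)\!)$ have trivial $H^1$. The resulting bundle on $\mathbb P^1$ has a Borel reduction of dominant degree $\lambda$.

At a regular semisimple point with coordinate $z$, diagonalize the Higgs field. After applying an element of $W$, the reduction lies in the big cell $N^-B/B$. Modify the bundle at that point by $z^\lambda$. Since $z^{-\lambda}N^-[[z]]z^\lambda\subset N^-[[z]]$, the reduction now has degree zero. So the new bundle is trivial. ∎

## 7. Singular fibers

We now prove Proposition 2.1.4.

### 7.1. The Cohen–Macaulay property

*Step 1.* The gradients of the $I_i$ are equivariant self-maps $\theta_i$ of $\mathfrak g$ and of $\check{\mathfrak g}$, which agree on $\mathfrak t$. For $c_i$ in the maximal ideal of $\Lambda[[u]]$, define the Tschirnhaus transformation
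$$\tau_c(\phi)=\phi+\sum c_i\theta_i(\phi).$$
It induces the same map on $\mathfrak c$ for both groups, and is formally invertible. So it gives isomorphisms $\mathrm{Def}(\phi,b)\cong\mathrm{Def}(\tau_c\phi,\tau_cb)$. At a node it multiplies the $\mathfrak{sl}_2$-component by a unit, so it preserves $\mathcal I_\pm$.

*Step 2.* Let $\check\phi\in\check{\mathfrak g}(\Lambda[[u]])$ deform a germ. We claim that for large $n$ there are $\sigma\in\mathrm{Op}_n(\Lambda)$ and $c$ such that $\psi(\sigma)$ is conjugate to $\tau_c\check\phi$.

Over the residue field, the differential of $(g,c)\mapsto\mathrm{Ad}(g)\tau_c\check\phi$ is surjective after inverting $u$. So its image contains $u^e\check{\mathfrak g}[[u]]$ for some $e$. By Hensel's lemma, the map reaches everything congruent to $\check\phi$ modulo $u^{2e+1}$. Lemma 6.1.1, with $l=2e+1$, then solves the problem over the residue field. It also shows that the linearized equation is surjective, so the solution lifts order by order to $\Lambda$.

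*Step 3.* Take a closed point of an étale chart of $Y$, with Higgs fields $\phi,\check\phi$. Let $\Lambda$ be the complete local ring of $\check M$ there, and let $z_1,\dots,z_l$ be the points where $\phi$ is irregular.

For each $i$, apply Step 2 to the germ of $\check\phi$ at $z_i$, obtaining $\sigma_i$ and a transformation $\tau_i$. By Lemma 6.4.1, choose $\phi_i'\in\mathfrak g_n$ realizing the germ of $\tau_i\phi$ and regular elsewhere. Let $R_i$ be the complete local ring of $\mathfrak g_n\times_{B_n}\mathrm{Spec}\,\Lambda$ at $\phi_i'$, and let $\mathcal E_i$ be the pullback of $\mathcal E$ to it.

The module $\mathcal E$ is MCM and $Y_n$ is flat over the smooth $\mathrm{Op}_n$. So $\mathcal E_i$ is flat over $\Lambda$, with MCM fibers.

By Lemma 5.1.1 and Step 1, both $\widehat{\mathcal O}_Y$ and $\widehat\bigotimes_\Lambda R_i$ are formally smooth over the same product of groupoids $\mathrm{Def}$. Hence there is a complete local ring $R$, formally smooth over both, over which the germs correspond. The $R$-module $\mathcal E'=\bigotimes\mathcal E_i$ is flat over $\Lambda$ with MCM fibers. So it is MCM, and it has rank one.

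*Step 4.* By Proposition 5.3.1, a singular prime of $R$ of height at most three is a conifold point. Its node specializes to one of the $z_i$. Its image in the $i$-th copy of $Y_n$ lies in $\Sigma$. In the other copies the Higgs field is everywhere regular, so $Y_n$ is smooth and $\mathcal E$ is free.

The modules $\mathcal I_\pm$ are cokernels of the usual $2\times2$ matrices in $x,y,\check x,\check y$, so they are compatible with pullback. By Proposition 6.3.1, $\mathcal E'\cong\mathcal I_{\varepsilon'}$ at every such prime. By (Par), $\mathcal E'$ is the pullback of $\bar{\mathcal P}$ or of its dual. Since $Y$ is Gorenstein, both sheaves are MCM. In particular they are flat over $M$ and over $\check M$.

### 7.2. The equivalence

We adapt the argument of [A], and may assume $k$ uncountable. Write $\mathcal P_{\check m}$ for the restriction of $\bar{\mathcal P}$ to $M_b\times\{\check m\}$. The sheaf $\bar{\mathcal P}$ is a line bundle where either field is regular, since $Y$ is smooth there. The multiplicativity isomorphisms of $\mathcal P$ for the actions of $P$ and $\check P$ extend to $\bar{\mathcal P}$, by uniqueness of reflexive extensions.

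Define
$$\mathcal H=Rp_{13*}\big(p_{21}^*\bar{\mathcal P}^\vee\otimes p_{23}^*\bar{\mathcal P}\big)\in D^b(\check M\times_U\check M).$$
We show that $\mathcal H[d]\cong\Delta_*\mathcal O$, where $\Delta$ is now the diagonal. Together with the symmetric statement, this proves Proposition 2.1.4.

*Step 1.* The homomorphism $\check P_b\to\mathrm{Pic}(M_b^\gamma)$ has finite kernel for every $b$.

The action of $P$ identifies $\omega_{M/U}$ with the pullback of $(\det\mathrm{Lie}\,P)^{-1}$. The Killing form identifies $\mathrm{Lie}\,P$ with $\mathrm{Lie}\,\check P$ over all of $U$. Taking the $d$-th exterior power of the Kodaira–Spencer map $\mathrm{Lie}\,\check P\to R^1\pi_*\mathcal O_{M^\gamma}$, followed by the trace, thus gives a function on $U$.

Over $B^\circ$, this identification of Lie algebras is $|W|^{-1}$ times the differential of the isogeny $\iota=\mathrm{Nm}\circ\kappa_{\mathfrak g}\circ\jmath:A_b\to\check A_b\cong A_b^\vee$. By 2.1.2 and the symmetry of the Deligne pairing, $\iota$ is symmetric. So $2\iota$ is the isogeny attached to a line bundle $\mathcal N$ on $A_b$. Our function is then a fixed nonzero multiple of $\int c_1(\mathcal N)^d/d!$, where we take $p>d$. It is therefore constant, and nonzero because $d\iota$ is invertible. Hence the Kodaira–Spencer map is injective at every $b$.

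*Step 2.* Suppose $(\check m_1,\check m_2)$ lies in the support of $\mathcal H$. Then $\mathcal P_{\check m_1}^\vee\otimes^L\mathcal P_{\check m_2}$ has a nonzero cohomology group $\mathsf H$ on some $M_b^\gamma$. Let $\mathcal N_{12}$ be the line bundle $\mathcal P_{\check m_1}^{-1}\otimes\mathcal P_{\check m_2}$ on the part $M_b^{0,reg}$ of $P_b$. Multiplicativity gives $\mathcal N_{12}\otimes\mathsf H\cong\mathcal O\otimes\mathsf H$. Taking determinants, $\mathcal N_{12}$ is torsion.

Let $\tilde M$ be the normalization of the coarse space of $M_b^0$. A fixed power of each $\mathcal P_{\check g}$ descends to the coarse space. Pullback of line bundles to $\tilde M$ is an affine morphism of Picard schemes [SGA6, XII.1.1]. By Step 1, the kernel of $\check P_b^0\to\mathrm{Pic}(\tilde M)$ is thus affine, so has dimension at most $\delta(b)$. Restriction from $\tilde M$ to the dense open regular part has countable kernel.

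Therefore, for fixed $\check m_1,\check m_2$, the set of $\check g\in\check P_b^0$ with $(\check m_1,\check g\check m_2)$ in the support has dimension at most $\delta(b)$. So the support over $b$ has dimension at most $d+\delta(b)$. By (H1), the part where $\check m_1$ or $\check m_2$ is irregular has smaller dimension. By (H2), the whole support has dimension at most $2d$, and its irregular part has dimension less than $2d$.

*Step 3.* The sheaf $p_{21}^*\bar{\mathcal P}^\vee\otimes p_{23}^*\bar{\mathcal P}$ is MCM, since it is flat over $M$ with MCM fibers. So $\mathcal H$ lies in degrees at most $d$. By Grothendieck duality, $\mathcal H^\vee$ lies in degrees at most $0$. The support has codimension at least $d$ in a Gorenstein stack. Hence $\mathcal H[d]$ is a Cohen–Macaulay sheaf of dimension $2d$.

At a regular point $(\check m,\check g\check m)$ of its support, $H^d(M_b^\gamma,\mathcal P_{\check g})\ne0$ for some $\gamma$. By Serre duality, $\mathcal P_{\check g}^{-1}$ has a nonzero section on $M_b^\gamma$. This bundle is numerically trivial, since $\pi_0(\check P_b)$ is finite, and $M_b^\gamma$ is connected and reduced. So the bundle is trivial.

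By Step 1 there are finitely many such $\check g$. Thus the support has dimension less than $2d$ over $U\setminus B^\circ$, and all its components meet the part over $B^\circ$.

*Step 4.* Evaluation and the trace give a map $\mathcal H[d]\to\Delta_*\mathcal O$. At a regular point with stabilizer $\check Z$, it induces
$$\bigoplus_\gamma H^d(M_b^\gamma,\mathcal O)\to k[\check Z].$$
This is onto, because the summands map nontrivially to the distinct characters of $\check Z$.

Over $B^\circ$ the two sheaves are isomorphic by [CZ2], so our surjection is an isomorphism there. By Step 3 the map is therefore injective. By (H1) and (H3), its cokernel is supported in codimension at least two in $\check M$. Since both sheaves are Cohen–Macaulay of the same dimension, the cokernel vanishes.

This proves Proposition 2.1.4, and with it Theorems 2.4.1 and 1.1.4. ∎
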